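# Large surgery and the action–linking inequality for Reeb flows

Claude

*Autonomous unpublished manuscript*

## Abstract

If a surface in a closed contact 3-manifold is bounded by Reeb orbits, then the Reeb flow crosses it at an average rate equal to its contact area divided by the contact volume. The action–linking problem asks whether this rate lies between the extreme rates of the periodic orbits. It originates in Hutchings' theorem on the mean action of disc maps, and has been answered for generic contact forms and for some special links.

In this paper we answer it for every contact form, every closed 3-manifold and every such surface. The proof uses a large surgery which leaves the Reeb flow on the link complement unchanged. It also gives the mean action inequality for every exact area-preserving diffeomorphism of a compact surface with boundary.

On rational homology spheres we prove a stronger statement, uniform over all invariant measures. It follows that the contact volume is determined by the periodic orbits, and that the given Reeb flow is carried by a supporting rational open book whose return time is almost constant.

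## Introduction

### Action and linking

Fix a positive contact form $\alpha$ on a closed, connected, oriented 3-manifold $M$, with Reeb vector field $R$ and flow $\varphi^t$. Write
$$\mathcal A(\gamma)=\int_\gamma\alpha\quad\text{and}\quad \operatorname{vol}(\alpha)=\int_M\alpha\wedge d\alpha .$$
Let $L$ be a link made of simple Reeb orbits $\gamma_i$. For a class $\Sigma\in H_2(M,L;\mathbb R)$ with boundary $\sum n_i\gamma_i$, put $\mathcal A(\Sigma)=\sum n_i\mathcal A(\gamma_i)$.

Every simple Reeb orbit $\gamma$ has an intersection number $\gamma\cdot\Sigma$. When $\gamma\subset L$ this means the rotation number relative to $\Sigma$, that is, the average number of times per period that the linearized flow crosses $\Sigma$ (cf. Definition 3.4). Our first main result compares these numbers with the volume.

**Theorem 0.1.** *For every $(M,\alpha)$, $L$ and $\Sigma$,*
$$\inf_\gamma\frac{\gamma\cdot\Sigma}{\mathcal A(\gamma)}\ \le\ \frac{\mathcal A(\Sigma)}{\operatorname{vol}(\alpha)}\ \le\ \sup_\gamma\frac{\gamma\cdot\Sigma}{\mathcal A(\gamma)},$$
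*where $\gamma$ ranges over the simple Reeb orbits.*

The components of $L$ have to be included, since on an irrational ellipsoid $L$ may contain every orbit. However, if their ratios are all smaller than the middle term, then the supremum can be taken over orbits disjoint from $L$. The same applies to the infimum with the inequality reversed.

The first result of this kind is due to Hutchings [Hut16], for flows arising from maps of the disc, and it has the form just described. Pirnapasov [Pir] removed Hutchings' assumption that the map is a rotation near the boundary. Weiler [Wei] treated maps of the annulus, and Nelson and Weiler [NW] obtained a weaker bound for certain elliptic torus knots in the tight 3-sphere. These results rest on computing the knot filtration on embedded contact homology for the link in question.

The general setting is due to Bechara Senior, Hryniewicz and Salomão [BHS]. They proved the inequality, using only orbits disjoint from $L$, when the Liouville measure can be approximated by periodic orbits. This covers Anosov flows and, by Irie [Iri], generic contact forms. The general case does not follow by taking a limit, because a perturbation creates long orbits which the original flow does not have.

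### A uniform version and rational open books

If $M$ is a rational homology sphere, then a Reeb orbit $\gamma$ has a linking number $\operatorname{lk}(\gamma,m)$ with every invariant measure $m$ (cf. Definition 6.1). An *orbit set* is a non-empty finite sum of simple orbits with positive integer coefficients. We extend $\mathcal A$ and $\operatorname{lk}$ linearly to orbit sets.

**Theorem 0.2.** *Suppose that $M$ is a rational homology sphere. For every $\alpha$ and every $\epsilon>0$ there is an orbit set $\Gamma$ such that*
$$\left|\frac{\operatorname{lk}(\Gamma,m)}{\mathcal A(\Gamma)}-\frac1{\operatorname{vol}(\alpha)}\right|<\epsilon$$
*for all invariant probability measures $m$.*

**Corollary 0.3.** *In the same situation, $M$ has a rational open book decomposition such that*

1. *the binding consists of Reeb orbits, and $R$ orients it as the boundary of the pages;*
2. *$R$ is positively transverse to the interiors of the pages; and*
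3. *the first return times to a page lie in an interval $[\tau,(1+\epsilon)\tau]$.*

Parts (1) and (2) say that the open book supports $\ker\alpha$ in the sense of [BEV], with $\alpha$ itself as the adapted form. Giroux's theorem [Gir] gives an open book only for some choice of form. For generic forms, Birkhoff sections were constructed in [CDHR, CM] and refined in [CHR25], but their boundary components are allowed to have both signs. Sections with positive boundary are known for skew Anosov flows [ABM].

### Large surgery along Reeb orbits

Our starting point is the construction behind Brown's surgery formula for embedded contact knot homology [Bro], which builds on [CGH]. Brown performs large surgery by attaching a collar with an explicit contact form to the knot complement and then filling. The flow on the complement does not change, and all the new orbits are explicit.

In [Bro] the Reeb slope turns in the collar until it reaches the filling slope. We keep the Reeb slope almost constant and let the contact planes turn instead. The closed 1-form dual to $\Sigma$, which is singular along $L$, then extends to a smooth form which can be added to the contact form *without changing any Reeb trajectory*. Theorem 0.1 follows by differentiating a Weyl law in this direction. The idea of differentiating a Weyl law is due to Marques, Neves and Song [MNS] and, for Reeb flows, to Irie [Iri].

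### Other results

Let $S$ be a compact connected surface with an area form $d\lambda$, and let $\psi$ be a diffeomorphism with $\psi^*\lambda-\lambda=df$. The *mean action* of a periodic orbit is the average of $f$ over it. The mean action of a boundary component is the common limit of the Birkhoff averages of $f$ at its points.

**Corollary 0.4.** *The Calabi invariant $\int_Sf\,d\lambda\big/\int_Sd\lambda$ lies in the closed convex hull of the mean actions of the interior periodic orbits and of the boundary components.*

There is no condition on the genus, the mapping class or the behaviour near $\partial S$. On general surfaces, mean action inequalities were known for generic Hamiltonian maps [PP].

**Corollary 0.5.** *Suppose that $M$ is a rational homology sphere, and let $\operatorname{lk}(\gamma,\gamma)$ denote the rotation number in the Seifert framing. Then*
$$\frac1{\operatorname{vol}(\alpha)}=\sup_\Gamma\inf_\gamma\frac{\operatorname{lk}(\Gamma,\gamma)}{\mathcal A(\Gamma)\mathcal A(\gamma)}=\inf_\Gamma\sup_\gamma\frac{\operatorname{lk}(\Gamma,\gamma)}{\mathcal A(\Gamma)\mathcal A(\gamma)},$$
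*where $\Gamma$ ranges over orbit sets and $\gamma$ over simple orbits.*

# Chapter 1. Spectral invariants

## 1. Definitions

The only input we need from holomorphic curves is the following theorem. Its last part rests on the Weyl law for embedded contact homology [CHR15].

**Theorem 1.1** ([Hut22, Section 1.3]). *A smooth contact form $\alpha$ on a closed 3-manifold determines numbers $c_k(\alpha)\in(0,\infty)$ for $k\ge1$, invariant under diffeomorphisms, such that*

1. *$c_k(r\alpha)=r\,c_k(\alpha)$ for $r>0$;*
2. *$c_k(\alpha)\le c_k(e^f\alpha)$ if $f\ge0$;*
3. *$c_k(\alpha)$ is the action of an orbit set; and*
4. *$c_k(\alpha)^2/k\to2\operatorname{vol}(\alpha)$ as $k\to\infty$.*

Our surgery will produce forms which are not smooth.

**Definition 1.2.** A *$C^1$ contact form* is a 1-form $\alpha$ of class $C^1$ with $\alpha\wedge d\alpha>0$. Its Reeb vector field is continuous, and a *Reeb orbit* is any closed integral curve.

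**Lemma 1.3.** *Each $c_k$ extends to $C^1$ contact forms, continuously in the $C^1$ topology, and Theorem 1.1(4) holds for the extension.*

*Proof.* Let $\alpha_u$ be a smooth path of contact forms. Gray's theorem gives an isotopy pulling $\alpha_u$ back to $e^{f_u}\alpha_0$, where $|\partial_uf_u|\le\sup|\dot\alpha_u(R_u)|$. By parts (1) and (2) of Theorem 1.1,
$$|\log c_k(\alpha_1)-\log c_k(\alpha_0)|\le\int_0^1\sup|\dot\alpha_u(R_u)|\,du. \tag{1.4}$$
A $C^1$ contact form has a convex $C^1$ neighbourhood consisting of contact forms with uniformly bounded Reeb vector fields. On the smooth forms in this neighbourhood, (1.4) shows that $\log c_k$ is Lipschitz for the $C^0$ norm, with a constant independent of $k$. Both claims follow, since the volume is $C^1$ continuous. ∎

## 2. Variation of the volume

**Lemma 2.1.** *Let $\alpha_u$, $u\in[0,1]$, be a family of contact forms on a closed 3-manifold, jointly of class $C^1$. Let $a\in\mathbb R$ and $\Lambda>0$. Suppose that*
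$$\int_\gamma\dot\alpha_u\ge a\int_\gamma\alpha_u$$
*for every $u$ and every Reeb orbit $\gamma$ of $\alpha_u$ of action at most $\Lambda$. Then for all $k$,*
$$c_k(\alpha_1)\ge\min\{e^ac_k(\alpha_0),\,e^{-|a|}\Lambda\}.$$

*Proof.* If we decrease $a$ slightly, the hypothesis holds for all families which are $C^1$ close to the given one. Indeed, the periods of such families are uniformly bounded below. By Arzelà–Ascoli, a sequence of orbits violating the inequality would therefore subconverge to an orbit of the given family violating the hypothesis. So by Lemma 1.3 we may assume that the family is smooth.

We may also assume, by the usual Sard–Smale argument, that the pairs $(u,\gamma)$ with $\gamma$ a simple orbit of $\alpha_u$ form a smooth 1-manifold. Almost every $u$ is a regular value of its projection to $[0,1]$. The regular points are covered by countably many smooth branches $u\mapsto\gamma_u$. Since Reeb orbits are critical points of the action, the action along a branch has derivative $\int_{\gamma_u}\dot\alpha_u$.

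The function $c(u)=c_k(\alpha_u)$ is Lipschitz by (1.4). At almost every $u$ it equals one of the countably many finite sums of branch actions, by Theorem 1.1(3). Two locally Lipschitz functions have the same derivative almost everywhere on the set where they agree. Hence $c'\ge ac$ almost everywhere on $\{c\le\Lambda\}$.

If $c\le\Lambda$ throughout, then $c(1)\ge e^ac(0)$. Otherwise we integrate from the last time at which $c\ge\Lambda$, and obtain $c(1)\ge e^{-|a|}\Lambda$. ∎

Taking $a=0$ and running a linear path in both directions, we see that
$$c_k(\alpha+df)=c_k(\alpha) \tag{2.2}$$
whenever $f$ is smooth and both forms are contact.

**Proposition 2.3.** *Let $\alpha$ be a $C^1$ contact form on a closed 3-manifold, and let $\beta$ be a $C^1$ 1-form with $\iota_Rd\beta=0$. If $\int_\gamma\beta\ge a\,\mathcal A(\gamma)$ for every Reeb orbit $\gamma$, then*
$$\int\beta\wedge d\alpha\ge a\operatorname{vol}(\alpha).$$

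*Proof.* Replacing $\beta$ by $\beta-a\alpha$, we may take $a=0$. For small $u\ge0$ the forms $\alpha+u\beta$ are contact and have the same oriented Reeb trajectories. Lemma 2.1 applies for every $\Lambda$, so $c_k(\alpha+u\beta)\ge c_k(\alpha)$ for all $k$. By Lemma 1.3 and Stokes' theorem,
$$0\le\operatorname{vol}(\alpha+u\beta)-\operatorname{vol}(\alpha)=2u\int\beta\wedge d\alpha+O(u^2).\qquad∎$$

# Chapter 2. Large surgery

## 3. Manifolds with invariant boundary

**Definition 3.1.** Let $N$ be a compact, connected, oriented 3-manifold bounded by tori, and let $\alpha$ be a $C^1$ contact form which is smooth on $\operatorname{int}(N)$. We say that $(N,\alpha)$ has *invariant boundary* if each boundary torus $T$ has a collar, with coordinate $\rho\ge0$, in which

1. $\alpha$ agrees to first order along $T$ with $\alpha_T+\rho\nu$, where $\alpha_T$ and $\nu$ are smooth 1-forms on $T$ and $\alpha_T$ is closed; and
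2. $|d\rho(R)|\le C\rho$ for some constant $C$.

On $T$ the Reeb vector field is smooth, being determined by $\alpha_T(R)=1$ and $\nu(R)=0$. By (2), no trajectory passes between $\operatorname{int}(N)$ and $\partial N$.

**Examples 3.2.**

1. A smooth contact form with $R$ tangent to $\partial N$ has invariant boundary. To obtain the collar, flow along an inward vector field tangent to $\ker\alpha$.

2. Let $L\subset M$ be a link of Reeb orbits. By the neighbourhood theorem for transverse knots, each component has cylindrical coordinates in which $\alpha=F(dt+r^2d\theta)$. As $\{r=0\}$ is an orbit, the transverse derivatives of $F$ vanish there. So $F=F_0(t)+r^2F_1(t,r,\theta)$ with $F_1$ smooth.

   The *blow-up* $N$ of $M$ along $L$ replaces each component by the torus $\{r=0\}$ with coordinates $(t,\theta)$. In the coordinate $\rho=r^2$ the form $\alpha$ is $C^1$, and (1) holds with
   $$\alpha_T=F_0\,dt,\qquad\nu=F_1(t,0,\theta)\,dt+F_0\,d\theta .$$
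   In the coordinate $r$ the field $R$ is smooth and tangent to the boundary, where it generates the linearized flow on normal rays. This gives (2). We will use $\rho$ when gluing, and $r$ when averaging along the flow.

**Lemma 3.3.** *Each boundary torus has a Reeb slope $s_T\in H_1(T;\mathbb R)$ such that, for every closed 1-form $\eta$ on $T$, the time averages of $\eta(R)$ converge uniformly to $\langle\eta,s_T\rangle$.*

*Furthermore, there is a class in $H^1(T;\mathbb R)$ which vanishes on $s_T$ and which contains, for every $\epsilon>0$, a closed form $\zeta$ such that $|\zeta(R)|<\epsilon$ and $\alpha_T\wedge\zeta$ is a positive multiple of $\alpha_T\wedge\nu$.*

*Proof.* A closed form near $\alpha_T$ with rational class is positive on $R$. So the flow on $T$ is a reparametrized suspension of a circle diffeomorphism. By the existence of the rotation number, the homology classes of long trajectories have a uniform limiting direction. The condition $\alpha_T(R)=1$ fixes the scale.

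A nowhere vanishing closed 1-form on a torus is linear in suitable coordinates. Hence there is a closed $\zeta_0$ with $\alpha_T\wedge\zeta_0$ a positive multiple of $\alpha_T\wedge\nu$. Subtract a multiple of $\alpha_T$ so that $\langle\zeta_0,s_T\rangle=0$. The flow preserves $\alpha_T$ and the orientation of $T$, so
$$\zeta=\frac1\tau\int_0^\tau(\varphi^t)^*\zeta_0\,dt$$
has the required properties for large $\tau$. ∎

**Definition 3.4.** Let $N$ be the blow-up along $L$, and let $\eta$ be a closed 1-form on $N$ dual to $\Sigma$. For a component $\gamma\subset L$ with boundary torus $T$, define $\gamma\cdot\Sigma:=\mathcal A(\gamma)\langle\eta,s_T\rangle$.

The goal of this chapter is the following theorem.

**Theorem 3.5.** *Let $(N,\alpha)$ have invariant boundary, and let $\eta$ be a closed 1-form on $N$. Suppose that $\int_\gamma\eta\ge a\,\mathcal A(\gamma)$ for every orbit in $\operatorname{int}(N)$, and that $\langle\eta,s_T\rangle\ge a$ for every boundary torus. Then*
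$$\int_N\eta\wedge d\alpha\ge a\operatorname{vol}(\alpha).$$

The integral depends only on the class of $\eta$, because $d\alpha$ restricts to zero on $\partial N$.

## 4. A contact form on the filled manifold

Fix $0<\epsilon<1/4$, and choose $\zeta$ on each torus as in Lemma 3.3. Call a smooth 1-form $\beta$ on $N$ *standard* if near each $T$ it equals $p\,\alpha_T+q\,\zeta$ for constants $p,q$. A form which is closed near $\partial N$ becomes standard after adding an exact form. Then $p=\langle\beta,s_T\rangle$, and neither $p$ nor $q$ depends on $\epsilon$.

**Proposition 4.1.** *There is a Dehn filling $\hat N=N\cup V$, where $V$ is a union of closed solid tori, with a $C^1$ contact form $\hat\alpha$ extending $\alpha$, such that the following hold.*

1. *$V$ has volume at most $\epsilon$, and every Reeb orbit lies in $\operatorname{int}(N)$ or in $V$.*
2. *Every standard form $\beta$ has a smooth extension $\hat\beta$, depending linearly on $\beta$, which on each solid torus satisfies*
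$$d\hat\beta=g\,d\hat\alpha\quad\text{and}\quad|\hat\beta(\hat R)-p|\le2\epsilon(|p|+|q|).$$
*Here $g$ is a function bounded by $|p|+|q|$ times a constant depending only on the filling.*

*Proof.* We treat one torus at a time.

**The collar.** Put $e=\zeta(R)$, a function on $T$ with $|e|<\epsilon$. The form $\zeta-e\alpha_T$ annihilates $R$, so it is a positive multiple of $\nu$. After multiplying $\rho$ by a positive function on $T$, we may assume that $\nu=\zeta-e\alpha_T$.

The classes of $\alpha_T$ and $\zeta$ form a basis of $H^1(T;\mathbb R)$. So there are values $\rho_0\in(-1,0)$, arbitrarily close to $0$, for which $\alpha_T+\rho_0\zeta$ vanishes on a primitive class $v\in H_1(T;\mathbb Z)$. Fix one, and let $\delta=|\rho_0|/3$.

Choose a smooth function $h(\rho)$ which equals $\rho$ near $0$, vanishes for $\rho\le-\delta$, and satisfies $|h'|\le1$. On $T\times[\rho_0,0]$ define
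$$\hat\alpha=(1-H)\,\alpha_T+\rho\,\zeta,\qquad H=h(\rho)\,e .$$
Near $\rho=0$ this is $\alpha_T+\rho\nu$, so it joins $\alpha$ in a $C^1$ manner. We compute
$$\hat\alpha\wedge d\hat\alpha=(1-H+\rho H_\rho)\,\alpha_T\wedge d\rho\wedge\zeta .$$
The coefficient is within $\epsilon$ of $1$. Hence $\hat\alpha$ is contact, and the collar has volume $O(|\rho_0|)$.

Let $(X,Y)$ be the frame on $T$ dual to $(\alpha_T,\zeta)$. Then
$$\hat R=\frac{X+H_\rho Y-(YH)\,\partial_\rho}{1-H+\rho H_\rho}. \tag{4.2}$$
As $YH=O(\rho)$, no trajectory crosses $\{\rho=0\}$.

**The filling.** Since $(\alpha_T,\zeta)$ is a closed coframe, $T$ has angle coordinates $(\theta_1,\theta_2)$ in which both forms have constant coefficients and the $\theta_2$-circles represent $v$. For $\rho\le-\delta$ we then have
$$\hat\alpha=\kappa\,d\theta_1+(\rho-\rho_0)(\kappa_1d\theta_1+\kappa_2d\theta_2),\qquad\kappa,\kappa_2\ne0 .$$
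Collapse the $\theta_2$-circles at $\rho=\rho_0$, and use $\sqrt{\rho-\rho_0}$ as a radial coordinate. This gives a solid torus on which $\hat\alpha$ is smooth and contact (a contact cut, cf. [Ler]). Part (1) follows by taking $|\rho_0|$ small.

**The extension.** Choose a smooth function $G(\rho)$, depending linearly on $(p,q)$, which equals $q$ on $[-\delta,0]$ and $p\rho_0$ near $\rho_0$. Set
$$\hat\beta=p\,\alpha_T+G(\rho)\,\zeta .$$
Near the core this is $p\kappa\,d\theta_1$, so it is smooth. We have $H=0$ on the support of $G'$, and therefore $d\hat\beta=G'\,d\rho\wedge\zeta=G'\,d\hat\alpha$. Finally, (4.2) gives
$$\hat\beta(\hat R)=\frac{p+qH_\rho}{1-H+\rho H_\rho}.$$
This implies the estimate, which holds on the core by continuity. ∎

For a blown-up orbit, $\alpha_T$ vanishes on the meridian. We may then take $v$ to be a longitude plus $n$ meridians with $n$ large, so that $\hat N$ is a large integral surgery on $L$.

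## 5. Proof of the action–linking inequality

*Proof of Theorem 3.5.* Make $\eta$ standard and apply Proposition 4.1. Then $\iota_{\hat R}d\hat\eta=0$ on all of $\hat N$. On $V$ we have $\hat\eta(\hat R)\ge a-C\epsilon$ and $|\hat\eta(\hat R)|\le C$, with $C$ independent of $\epsilon$. So every orbit in $\hat N$ satisfies $\int_\gamma\hat\eta\ge(a-C\epsilon)\mathcal A(\gamma)$, and Proposition 2.3 gives
$$\int_{\hat N}\hat\eta\wedge d\hat\alpha\ge(a-C\epsilon)\operatorname{vol}(\hat\alpha).$$
Since $\hat\eta\wedge d\hat\alpha=\hat\eta(\hat R)\,\hat\alpha\wedge d\hat\alpha$, the region $V$ contributes $O(\epsilon)$ to each side. Let $\epsilon$ tend to $0$. ∎

*Proof of Theorem 0.1.* Let $N$ be the blow-up along $L$, and let $\eta$ be dual to $\Sigma$. By Poincaré–Lefschetz duality and Stokes' theorem,
$$\int_N\eta\wedge d\alpha=\int_\Sigma d\alpha=\mathcal A(\Sigma). \tag{5.1}$$
Now apply Theorem 3.5 to $\eta$ and to $-\eta$. ∎

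*Proof of Corollary 0.4.* Adding a constant to $f$ shifts all the quantities equally, so assume that $f>0$. Let $N$ be the quotient of $S\times\mathbb R$ by $(x,t)\mapsto(\psi(x),t-f(x))$. The form $dt+\lambda$ descends to a contact form as in Examples 3.2(1), of volume $\int_Sf\,d\lambda$. Its return map to $S$ is $\psi$, and its return time is $f$.

Let $\eta$ be dual to $S$, so that $\int_N\eta\wedge d\alpha=\int_Sd\lambda$. The numbers $\int_\gamma\eta/\mathcal A(\gamma)$ and $\langle\eta,s_T\rangle$ are the reciprocals of the mean actions. Apply Theorem 3.5 to $\pm\eta$. ∎

# Chapter 3. Linking with invariant measures

Throughout this chapter $M$ is a rational homology sphere.

## 6. Structure of the proof

**Definition 6.1.** For a simple orbit $\gamma$, let $\eta_\gamma$ be a closed 1-form on the blow-up along $\gamma$ whose periods are the linking numbers with $\gamma$. For a finite signed invariant measure $\mu$ on $M$, define
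$$\operatorname{lk}(\gamma,\mu):=\int\eta_\gamma(R)\,d\tilde\mu,$$
where $\tilde\mu$ is any invariant lift of $\mu$ to the blow-up.

Two lifts differ only on the boundary torus, so the value is independent of the lift by Lemma 3.3. A weak limit of lifts is a lift of the limit. Hence $\operatorname{lk}(\gamma,\cdot)$ is continuous on the compact convex set $\mathcal M$ of invariant probability measures.

If $\mu$ is the time measure on a simple orbit $\gamma'$, of mass $\mathcal A(\gamma')$, we recover $\operatorname{lk}(\gamma,\gamma')$. For $\gamma'=\gamma$ this is the rotation number of Definition 3.4.

**Proposition 6.2.** *Let $\mu$ be a finite signed invariant measure. If $\operatorname{lk}(\gamma,\mu)\ge a\,\mathcal A(\gamma)$ for every simple orbit $\gamma$, then $\mu(M)\ge a\operatorname{vol}(\alpha)$.*

We first deduce the remaining statements of the introduction.

*Proof of Theorem 0.2 from Proposition 6.2.* Consider the affine functions $\ell_\gamma=\operatorname{lk}(\gamma,\cdot)/\mathcal A(\gamma)$ in $C(\mathcal M)$. Suppose that the constant $1/\operatorname{vol}(\alpha)$ is not in their closed convex hull. By Hahn–Banach there are a signed measure $\Phi$ on $\mathcal M$ and a number $a$ such that
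$$\Phi(\ell_\gamma)\ge a>\Phi(1)/\operatorname{vol}(\alpha)\quad\text{for all }\gamma .$$
Then $\mu=\int m\,d\Phi(m)$ contradicts Proposition 6.2.

So some finite convex combination of the $\ell_\gamma$ is uniformly within $\epsilon$ of $1/\operatorname{vol}(\alpha)$. Perturb the coefficients of the orbits to be rational, and clear denominators. ∎

*Proof of Corollary 0.3.* We use the averaging argument of Schwartzman and Fried [Sch, Fri]. Take $\Gamma=\sum n_i\gamma_i$ from Theorem 0.2 with a sufficiently small error, and blow up along the $\gamma_i$. Let $\eta$ represent the primitive integral class which is a positive multiple of $\sum n_i[\eta_{\gamma_i}]$. Choose it with constant coefficients on each boundary torus, so that $\eta(\partial_\theta)>0$ there.

For some $\tau>0$, the integrals of $\eta(R)$ against all invariant probability measures on $N$ lie strictly between $1/((1+\epsilon)\tau)$ and $1/\tau$. The same is then true of all sufficiently long time averages. After averaging $\eta$ along the flow, it is true of $\eta(R)$ pointwise. The inequality $\eta(\partial_\theta)>0$ survives, because the boundary flow carries oriented meridians to oriented meridians.

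Integrating $\eta$ gives a fibration $N\to\mathbb R/\mathbb Z$. Its fibres are transverse to the flow and to the meridians, so they blow down to the pages of a rational open book. The multiplicity of a page along $\gamma_i$ is the period of $\eta$ on the meridian, which is positive. The bounds on $\eta(R)$ give (3). ∎

*Proof of Corollary 0.5.* For every $\Gamma$, Theorem 0.1 shows that $1/\operatorname{vol}(\alpha)$ lies between the infimum and the supremum over $\gamma$. Theorem 0.2 provides orbit sets for which both are arbitrarily close to it. ∎

When $\mu$ is carried by finitely many orbits, Proposition 6.2 is Theorem 0.1. We will represent the rest of $\mu$ by thin tubes of flux which follow long trajectories and are then closed up.

There is a conflict between two limits. We need a fixed tube in order to apply the Weyl law, but the tube must be refined as $k$ grows if the orbits seen by $c_k$ are to be close to true ones. We resolve this by transferring the flux from a fixed tube to a finer one. The estimates of Section 8 show that this changes $\log c_k$ very little, uniformly in $k$.

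## 7. A Gauss integral

The statements are unchanged by rescaling $\alpha$. We may therefore fix finitely many embedded flow boxes $[-20,20]\times D$, where $D$ is the closed unit disc and $R=\partial_t$, whose subsets $(-1,1)\times\operatorname{int}(\frac12D)$ cover $M$. Fix also a metric in which $|\alpha|\le1$.

On the blow-up of $M\times M$ along the diagonal there is a smooth 2-form $\Omega$ which has integral $\pm1$ on each boundary sphere, and whose differential is the difference of the two pullbacks of a unit volume form [BC]. With the appropriate sign, Stokes' theorem gives
$$\operatorname{lk}(c,c')=\int_{c\times c'}\Omega$$
for disjoint closed curves. As a form on the complement of the diagonal, $\Omega$ is $O(\operatorname{dist}^{-2})$. The estimates below follow the approach to asymptotic linking of Arnold [Arn] and Ghys [Ghy].

A *piece* is either a Reeb trajectory of duration at most $1$, or a straight segment in the part $[-10,10]\times\frac34D$ of a flow box.

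**Lemma 7.1.** *There is a constant $C_0$ such that $\int_{I\times I'}|\Omega|\le C_0$ for disjoint pieces $I$ and $I'$, provided that one is a Reeb trajectory or both are straight in the same flow box.*

*Proof.* This is clear unless the pieces are very close, in which case both are straight in a single flow box. Parametrize them linearly by $s,s'\in[0,1]$, and let $n(s,s')\in S^2$ be the direction from one to the other. As $\Omega$ is smooth on the blow-up, the integrand is at most a constant times
$$1+|n_s|+|n_{s'}|+|n_s\wedge n_{s'}| .$$
A segment subtends an angle of at most $\pi$ at any point, which bounds the integrals of the middle terms. The last term integrates to the solid angle of a parallelogram, which is at most $2\pi$. ∎

**Lemma 7.2.** *Let $\gamma$ be a simple orbit. If $\mu(\gamma)=0$, then*
$$\operatorname{lk}(\gamma,\mu)=\int_M\Big(\int_{\gamma\times\varphi^{[0,1]}(y)}\Omega\Big)d\mu(y).$$
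*For every $\mu$ we have $|\operatorname{lk}(\gamma,\mu)|\le C\,\mathcal A(\gamma)\|\mu\|$, where $C$ depends only on $\alpha$.*

*Proof.* Integrating $\Omega$ over $\gamma$ gives a 1-form on $M\smallsetminus\gamma$ with the same periods as $\eta_\gamma$. It is therefore $\eta_\gamma+df$ for a function $f$ on $M\smallsetminus\gamma$. By Lemma 7.1 the function $f\circ\varphi^1-f$ is bounded. Its Birkhoff averages tend to zero along the return times of any recurrent point, so its integral vanishes. This proves the formula, and Lemma 7.1 gives the bound when $\mu(\gamma)=0$.

It remains to bound $\operatorname{lk}(\gamma,\gamma)$. Follow a trajectory very close to $\gamma$ for $n$ turns, and close it by two straight pieces avoiding $\gamma$. The resulting loop has linking number $n\operatorname{lk}(\gamma,\gamma)+o(n)$ with $\gamma$. By Lemma 7.1 this is at most $Cn\,\mathcal A(\gamma)^2$ in absolute value. ∎

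## 8. Tubes along long trajectories

Call an invariant measure *diffuse* if it gives mass zero to every Reeb orbit. It then gives mass zero to every trajectory.

**Proposition 8.1.** *Let $\mu_\pm$ be finite positive diffuse invariant measures, $L$ a link of Reeb orbits, and $\epsilon>0$. There are continuous functions $b_\pm$ on $M$, a compact set $B\subset M\smallsetminus L$, numbers $\delta_j\le\epsilon$ tending to $0$, and smooth 1-forms $\beta^j_\pm$ for $j\ge0$, each closed near $L$, with the following properties. Write $d\beta^j_\pm=\iota_{W^j_\pm}(\alpha\wedge d\alpha)$.*

1. *$\big|\operatorname{lk}(\gamma,\mu_\pm)-\int_\gamma b_\pm\,dt\big|\le\epsilon\,\mathcal A(\gamma)$ for every simple orbit $\gamma$.*
2. *$\big|\int_M\beta^j_\pm\wedge d\alpha-\mu_\pm(M)\big|\le\epsilon$.*
3. *If $W$ is a finite non-negative combination of the $W^j_\pm$, then $R+W$ is a positive multiple of a smooth nowhere vanishing field $Z$, which depends smoothly on the coefficients. We have $Z=R$ outside $B$, and $|Z-R|$ is at most the largest $\delta_j$ among the indices which occur.*
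4. *There are constants $C_j$ such that every trajectory $c$ of any such $Z$, of duration $\tau$, satisfies*
$$\Big|\int_c\beta^j_\pm-\int_cb_\pm\,dt\Big|\le\epsilon\tau+C_j .$$

*Proof.* Let $\epsilon_1>0$ be a sufficiently small multiple of $\epsilon$, the factor depending only on the flow and on $C_0$.

**1. The functions $b_\pm$.** Let $U_r(x)$ be the closed $r$-neighbourhood of $\varphi^{[-3,3]}(x)$. Gronwall's inequality gives a constant $\kappa\ge1$ with the following property.

> (∗) Suppose that two curves have velocity within $r$ of $R$, and come within distance $r$ of each other at times $t$ and $t'$ respectively. If $x$ is the position of the first at some time in $[t-1,t]$, then the second lies in $U_{\kappa r}(x)$ during $[t'-1,t'+1]$.

Since the $\mu_\pm$ are diffuse and $M$ is compact, we can choose $r$ so that $\mu_\pm(U_{2\kappa r}(x))\le\epsilon_1$ for all $x$. Multiply $\Omega$ by a cut-off function which vanishes near the diagonal and equals $1$ at distance at least $r$, and call the result $\Omega_r$. Let $Q(x,y)$ be its value on the pair $(R(x),0)$, $(0,R(y))$, and define
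$$b_\pm(x)=\int Q(x,y)\,d\mu_\pm(y).$$

Cut $\gamma$ into at most $2\mathcal A(\gamma)$ pieces. In the formula of Lemma 7.2, the form $\Omega_r$ contributes $\int_\gamma b_\pm\,dt$. By Lemma 7.1 and (∗), the form $\Omega-\Omega_r$ contributes at most $C_0\epsilon_1$ for each piece. This proves (1).

By equicontinuity, $\mu_\pm$ has a weakly open neighbourhood $\mathcal U_\pm$ among positive measures, whose members $m$ satisfy, for all $x$,
$$|m(M)-\mu_\pm(M)|\le\epsilon_1,\qquad m(U_{\kappa r}(x))\le2\epsilon_1,\qquad\Big|\int Q(x,y)\,dm(y)-b_\pm(x)\Big|\le\epsilon_1. \tag{8.2}$$
By ergodic decomposition there are distinct ergodic probability measures $m_1,\dots,m_n$, none carried by $L$, and weights $w_i^\pm\ge0$ such that $\sum_iw_i^\pm m_i\in\mathcal U_\pm$.

**2. The tubes.** For each $i$ choose a recurrent point which is generic for $m_i$. After moving it along the flow, it is a point $(0,p_i)$ of one of our flow boxes, with $p_i\in\frac12D$. These points lie on different trajectories. So for small squares $D_i$ centred at $p_i$, the boxes $B_i=[0,8]\times D_i$ are disjoint from each other and from $L$. Put $B=\bigcup B_i$, and call the sets $[s-1,s]\times D_i$, for $s=1,\dots,8$, the *slots*.

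Fix $i$. The trajectory of $(0,p_i)$ returns to points $(0,q_j)$ at times $\tau_{ij}\to\infty$, with $q_j\to p_i$. The holonomy from $(8,p_i)$ to $(0,q_j)$ is an orientation-preserving germ $g_j$ of the plane. We claim that
$$g_j^{-1}=h_8\circ\dots\circ h_1,$$
where $h_s$ changes only the first coordinate for odd $s$, changes only the second for even $s$, and has positive derivative in the coordinate it changes.

To see this, take $h_1,h_2$ to be translations carrying $q_j$ to $p_i$. Every matrix in $SL_2(\mathbb R)$ is a product of four alternating shears. So we can choose linear shears $h_3,\dots,h_6$ about $p_i$ such that the remaining germ $(G_1,G_2)$ has positive scalar derivative at $p_i$. Then $h_7(x,y)=(G_1(x,y),y)$ determines $h_8$.

For $p$ near $p_i$, define a closed curve $K^{ij}_p$ as follows. Flow from $(8,p)$ to $(0,g_j(p))$. Then cross slot $s$, from its entry point $z$, along
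$$t\mapsto\big(s-1+t,\ (1-\chi(t))z+\chi(t)h_s(z)\big),\qquad t\in[0,1].$$
Here $\chi$ is a fixed smooth function which increases from $0$ to $1$ and is constant near the ends.

We restrict $p$ to a sufficiently small disc, depending on $j$. The curves then define a local diffeomorphism from a solid torus to $M\smallsetminus L$, and their velocities are within some $\delta_j\to0$ of $R$. Average them against a smooth probability density $f_{ij}(p)\,dp$ with compact support in the disc. The resulting closed current is given by a smooth closed 2-form $\omega_{ij}$. As $H^2(M;\mathbb R)=0$, we can choose $\beta^j_\pm$ with
$$d\beta^j_\pm=\sum_i\frac{w^\pm_i}{\tau_{ij}}\,\omega_{ij}.$$

At each point $W^j_\pm$ is a non-negative combination of velocities of these curves. Normalize $R+W$ so that it equals $R$ outside $B$ and has $dt=1$ inside $B$. The result $Z$ is a convex combination of $R$ and these velocities, which proves (3). The essential feature of the construction is that *in each slot, all the fields $Z$ and all the curves $K^{ij}_p$ preserve the same transverse coordinate.*

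**3. Straightening.** For a curve $c$ which is a trajectory of some $Z$, or one of the $K^{ij}_p$, define $\bar c$ by replacing each passage through a slot with the straight segment having the same ends. Let $m^j_\pm$ be the average of the time measures on the curves $\bar K^{ij}_p$, with the weights $w_i^\pm\tau_{ij}^{-1}f_{ij}(p)\,dp$. If the discs are small enough, then $m^j_\pm\to\sum_iw_i^\pm m_i$.

After discarding finitely many $j$ and renumbering, we may assume that all $m^j_\pm$ lie in $\mathcal U_\pm$, and that $\delta=\sup\delta_j$ is as small as we wish compared with $r$, $\epsilon_1$ and the distances between the boxes. Part (2) now follows from (8.2), since
$$\int\beta^j_\pm\wedge d\alpha=\int\alpha\wedge d\beta^j_\pm=(1+O(\delta))\,m^j_\pm(M).$$

Cut the straightened curves into pieces, namely the slot segments and Reeb trajectories of duration $1$, with at most one shorter piece between consecutive visits to $B$. Any two disjoint pieces satisfy
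$$\int_{I\times I'}|\Omega|\le C_0+1. \tag{8.3}$$
This is Lemma 7.1, except for slot segments in different boxes. Those are a definite distance apart and are $O(\delta)$-close in $C^1$ to Reeb trajectories, so (8.3) holds for them when $\delta$ is small.

**4. The estimate.** Let $c$ be a trajectory of $Z$ of duration $\tau$. At the cost of a bounded error we may assume that its ends are not in $\operatorname{int}(B)$. Close it by an arc $c'$ of bounded length outside $\operatorname{int}(B)$. Then $\int_{c\cup c'}\beta^j_\pm$ is the weighted average of the numbers $\operatorname{lk}(c\cup c',K^{ij}_p)$.

For almost every $p$ the two curves are disjoint, and in each slot the preserved coordinate takes different values on their passages. Straightening moves each passage within its own plane, so the curves never cross. Hence
$$\operatorname{lk}(c\cup c',K^{ij}_p)=\int_{c'\times\bar K^{ij}_p}\Omega+\int_{\bar c\times\bar K^{ij}_p}\Omega_r+\int_{\bar c\times\bar K^{ij}_p}(\Omega-\Omega_r).$$
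We take the weighted average of each term.

- The first is bounded by a constant depending on $j$. This is because $m^j_\pm$ has bounded density and $\operatorname{dist}^{-2}$ is integrable in dimension three.
- The second differs from $\int_cb_\pm\,dt$ by at most $2\epsilon_1\tau$ when $\delta$ is small. This follows from (8.2), since all velocities are within $O(\delta)$ of $R$ and $\bar c$ is within $O(\delta)$ of $c$.
- For the third, fix a piece $I$ of $\bar c$ starting at $x$. A time interval of length $2$ meets at most six pieces. So by (∗), the number of pieces of $\bar K^{ij}_p$ which come within $r$ of $I$ is at most three times the time this curve spends in $U_{\kappa r}(x)$. By (8.2) and (8.3), the piece $I$ contributes at most $6(C_0+1)\epsilon_1$. There are at most $2\tau+1$ pieces $I$.

This proves (4). ∎

## 9. Proof of the uniform version

*Proof of Proposition 6.2.* Fix $0<\epsilon<1/8$. The letter $C$ will denote constants depending only on $\alpha$, $\mu$ and $a$.

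Only countably many orbits have non-zero mass. So, up to a remainder of norm at most $\epsilon$, we can write $\mu$ as $\mu_0+\mu_+-\mu_-$. Here the $\mu_\pm$ are positive and diffuse, and $\mu_0$ is a combination, with real coefficients $n_i$, of the time measures on the components $\gamma_i$ of a link $L$.

Let $N$ be the blow-up along $L$, and put $\eta=\sum n_i\eta_{\gamma_i}$. By (5.1), $\int_N\eta\wedge d\alpha=\mu_0(M)$. Apply Proposition 8.1. By its first part, Lemma 7.2 and the symmetry of linking numbers, every orbit satisfies
$$\int_\gamma\eta+\int_\gamma(b_+-b_-)\,dt\ge(a-C\epsilon)\,\mathcal A(\gamma). \tag{9.1}$$
For $\gamma\subset L$ the first term means $\mathcal A(\gamma)\langle\eta,s_T\rangle$.

**1. A path of forms.** Make $\eta$ and the $\beta^j_\pm$ standard by adding exact forms, which changes only the constants $C_j$. The forms $\beta^j_\pm$ have $q=0$. By Proposition 8.1(4), their coefficient $p$ at $\gamma_i$ is within $\epsilon$ of the average of $b_\pm$ over $\gamma_i$, so it is bounded independently of $j$.

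We can therefore apply Proposition 4.1 with a parameter so small that, for all these forms, the error in part (2) of that proposition is at most $\epsilon$. We also arrange that $V$ contributes at most $\epsilon$ to the volume, and to the integrals of these forms against $d\hat\alpha$.

For $j\ge1$ define
$$\theta_0=\hat\beta^0_-,\qquad\theta_1=\hat\beta^j_-,\qquad\theta_2=\hat\eta+\hat\beta^j_+,\qquad\theta_3=\hat\eta+\hat\beta^0_+ .$$
Interpolate linearly to obtain $\theta_u$ for $u\in[0,3]$, and for $\sigma>0$ set $\alpha_u=\hat\alpha+\sigma\theta_u$. Notice that $\alpha_0$ and $\alpha_3$ do not depend on $j$.

On $N$, the kernel of $d\alpha_u$ is spanned by a field $Z_u$ as in Proposition 8.1(3). On $V$ we have $d\alpha_u=(1+\sigma g_u)\,d\hat\alpha$, and we put $Z_u=\hat R$. There is a constant $E$, independent of $j$, $u$ and $\sigma$, such that

- $|g_u|\le E$ and $|\theta_u(Z_u)|\le E$ on $V$; and
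- $\big|\int_c\theta_u\big|\le E\tau+C'_j$ for all trajectories $c$ of $Z_u$ in $N$ of duration $\tau$, where $C_j'$ does not depend on $c$ or $u$.

Take $\sigma\le\epsilon/E$, and small enough that $\alpha_0$ and $\alpha_3$ are contact.

**2. The contact condition.** Put $G_u=\alpha_u(Z_u)$. This is at least $1/2$ on a neighbourhood of $V$. On $N$ its average over any sufficiently long time $\tau_0$ is at least $1/2$. With $\varphi_u^t$ the flow of $Z_u$, the function
$$f_u=\int_0^{\tau_0}(1-t/\tau_0)\,G_u\circ\varphi_u^t\,dt$$
is bounded on $N$ and smooth on $\operatorname{int}(N)$, and $G_u+Z_uf_u$ equals that average.

Choose a cut-off function $\chi$ which vanishes near $V$ and equals $1$ outside the neighbourhood above. Since $Z_u(\log\rho)$ is bounded, we can make $Z_u\chi$ arbitrarily small by letting $\chi$ vary slowly with $\log\rho$. Then
$$\big(\alpha_u+d(\chi f_u)\big)(Z_u)=(1-\chi)G_u+\chi(G_u+Z_uf_u)+f_u\,Z_u\chi>0 .$$
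So $\alpha_u'=\alpha_u+d(\chi f_u)$ is a path of contact forms, of class $C^1$ on each of the three unit intervals. Its Reeb orbits are the closed trajectories $c$ of $Z_u$. Such an orbit, of duration $\tau$, has action within $2\epsilon\tau$ of $\tau$, and $\int_c\dot\alpha'_u=\sigma\int_c\dot\theta_u$.

**3. The orbits.** For closed trajectories the constant $C_j$ in Proposition 8.1(4) can be dropped, by iterating. Hence for $u$ in $[0,1]$ or $[2,3]$, every orbit in $\operatorname{int}(N)$ satisfies
$$\Big|\int_c\dot\theta_u\Big|\le C\epsilon\tau. \tag{9.2}$$
The same holds for orbits in $V$, by the bounds on $p$ and Proposition 4.1(2).

Now let $u\in[1,2]$. We claim that for each $\Lambda$, once $j$ is large, all orbits of duration $\tau\le2\Lambda$ satisfy
$$\int_c\dot\theta_u\ge(a-C\epsilon)\tau. \tag{9.3}$$
For orbits in $V$, this follows from (9.1) for the components of $L$, together with Proposition 4.1(2).

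For an orbit in $\operatorname{int}(N)$, Proposition 8.1(4) shows that $\int_c\dot\theta_u$ is within $2\epsilon\tau$ of the left-hand side of (9.1) evaluated on $c$. If $c$ misses $B$ then it is a Reeb orbit of $\alpha$, and (9.1) applies directly.

Finally, for these values of $u$ we have $|Z_u-R|\le\delta_j$. So as $j\to\infty$, any sequence of orbits which meet $B$ and have duration at most $2\Lambda$ subconverges in $C^1$ to a Reeb orbit of $\alpha$. The limit meets $B$, and so is disjoint from $L$. The left-hand side of (9.1) therefore converges along the subsequence. This proves the claim, after increasing $C$ by $1$.

**4. Conclusion.** Fix $k$. Choose $\Lambda$ much larger than $c_k(\alpha_0)$, and then choose $j$ so that (9.3) holds. Apply Lemma 2.1 to each of the three intervals, using (9.2) and (9.3), and apply (2.2) at the two ends. We obtain
$$c_k(\alpha_3)\ge e^{\sigma(a-C\epsilon)}c_k(\alpha_0).$$
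Nothing in this inequality depends on $j$, so it holds for all $k$. By Lemma 1.3,
$$\operatorname{vol}(\hat\alpha+\sigma\theta_3)\ge e^{2\sigma(a-C\epsilon)}\operatorname{vol}(\hat\alpha+\sigma\theta_0)$$
for all small $\sigma>0$. Differentiating at $\sigma=0$ gives
$$\int_{\hat N}(\hat\eta+\hat\beta^0_+-\hat\beta^0_-)\wedge d\hat\alpha\ge(a-C\epsilon)\operatorname{vol}(\hat\alpha).$$
By (5.1) and Proposition 8.1(2), the left-hand side is within $C\epsilon$ of $\mu(M)$. Also $\operatorname{vol}(\hat\alpha)$ is within $\epsilon$ of $\operatorname{vol}(\alpha)$. Letting $\epsilon$ tend to $0$ completes the proof. ∎

## 10. Further questions

**Positive first Betti number.** Theorem 0.1 holds on every closed 3-manifold, but we have proved Theorem 0.2 only on rational homology spheres. In general the forms $\omega_{ij}$ need not be exact. Large surgery removes the corresponding obstruction for periodic orbits, and we do not know a substitute for diffuse measures.

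**Omitting the link.** We have not determined when both inequalities of Theorem 0.1 hold using only orbits disjoint from $L$. The irrational ellipsoid shows that some hypothesis is necessary.

**Integral open books.** The multiplicities of the binding in Corollary 0.3 come from the Hahn–Banach theorem, and we have no control over them. It would be interesting to know whether they can all be taken equal to $1$ if condition (3) is dropped.

## Bibliography

[ABM] M. Asaoka, C. Bonatti and T. Marty. *Oriented Birkhoff sections of Anosov flows*. J. Topol. 17 (2024).

[Arn] V. I. Arnold. *The asymptotic Hopf invariant and its applications*. Selecta Math. Soviet. 5 (1986).

[BC] R. Bott and A. S. Cattaneo. *Integral invariants of 3-manifolds*. J. Differential Geom. 48 (1998).

[BEV] K. L. Baker, J. B. Etnyre and J. Van Horn-Morris. *Cabling, contact structures and mapping class monoids*. J. Differential Geom. 90 (2012).

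[BHS] D. Bechara Senior, U. L. Hryniewicz and P. A. S. Salomão. *On the relation between action and linking*. J. Mod. Dyn. 17 (2021).

[Bro] T. Brown. *Embedded contact knot homology and a surgery formula*. PhD thesis, University of Cambridge, 2018. arXiv:1902.03688.

[CDHR] V. Colin, P. Dehornoy, U. Hryniewicz and A. Rechtman. *Generic properties of 3-dimensional Reeb flows: Birkhoff sections and entropy*. arXiv:2202.01506.

[CGH] V. Colin, P. Ghiggini and K. Honda. *Embedded contact homology and open book decompositions*. arXiv:1008.2734.

[CHR15] D. Cristofaro-Gardiner, M. Hutchings and V. G. B. Ramos. *The asymptotics of ECH capacities*. Invent. Math. 199 (2015).

[CHR25] V. Colin, U. Hryniewicz and A. Rechtman. *Homoclinic orbits, Reeb chords and nice Birkhoff sections for Reeb flows in 3D*. arXiv:2501.11725.

[CM] G. Contreras and M. Mazzucchelli. *Existence of Birkhoff sections for Kupka–Smale Reeb flows of closed contact 3-manifolds*. Geom. Funct. Anal. 32 (2022).

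[Fri] D. Fried. *The geometry of cross sections to flows*. Topology 21 (1982).

[Ghy] É. Ghys. *Right-handed vector fields & the Lorenz attractor*. Jpn. J. Math. 4 (2009).

[Gir] E. Giroux. *Géométrie de contact: de la dimension trois vers les dimensions supérieures*. Proceedings of the ICM, Beijing, 2002.

[Hut16] M. Hutchings. *Mean action and the Calabi invariant*. J. Mod. Dyn. 10 (2016).

[Hut22] M. Hutchings. *Elementary spectral invariants and quantitative closing lemmas for contact three-manifolds*. arXiv:2208.01767.

[Iri] K. Irie. *Equidistributed periodic orbits of $C^\infty$-generic three-dimensional Reeb flows*. J. Symplectic Geom. 19 (2021).

[Ler] E. Lerman. *Contact cuts*. Israel J. Math. 124 (2001).

[MNS] F. C. Marques, A. Neves and A. Song. *Equidistribution of minimal hypersurfaces for generic metrics*. Invent. Math. 216 (2019).

[NW] J. Nelson and M. Weiler. *Torus knotted Reeb dynamics and the Calabi invariant*. Preprint, 2023.

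[Pir] A. Pirnapasov. *Hutchings' inequality for the Calabi invariant revisited with an application to pseudo-rotations*. Preprint, 2021.

[PP] A. Pirnapasov and R. Prasad. *Generic equidistribution for area-preserving diffeomorphisms of compact surfaces with boundary*. Preprint, 2022.

[Sch] S. Schwartzman. *Asymptotic cycles*. Ann. of Math. 66 (1957).

[Wei] M. Weiler. *Mean action of periodic orbits of area-preserving annulus diffeomorphisms*. J. Topol. Anal. 13 (2021).
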